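\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inc}{inc}
\newcommand{\der}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\pl}{\parallel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
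\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Embedded eigenvalues in smooth media]{Embedded eigenvalues for differential forms and electromagnetic scattering in smooth media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth positive definite medium can confine a wave to a bounded region. For every frequency there is a smooth lossless bianisotropic medium in $\R^3$, equal to the vacuum outside a ball, in which Maxwell's equations have a compactly supported time-harmonic solution. For the Laplace operator on co-closed $p$-forms defined by a smooth bundle metric, embedded eigenvalues can occur precisely when $d\geq 4$ and $1\leq p\leq d-2$. The same construction shows that unique continuation fails in three-dimensional linear elasticity with smooth coefficients, arbitrarily close to any isotropic medium.
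\end{abstract}

\maketitle

\section{Introduction and main theorems}

Let $X$ be a connected oriented Riemannian manifold of dimension $d\geq2$ which, outside a compact set, is isometric to the exterior of a ball in $\R^d$. Let $M\subset X$ be a connected open set whose complement, the obstacle, is compact and possibly empty. By a \emph{bundle metric} we mean a smooth real inner product on $\Lambda^\bullet T^*M$ that makes forms of different degrees orthogonal and is the Euclidean one near infinity. Together with the volume form it determines the formal adjoint $\delta$ of $\der$ and the elliptic operator $\Delta=\der\delta+\delta\der$. This is the setting in which Strohmaier and Waters \cite{SW} derive a Birman--Krein formula for co-closed forms. The bundle metric describes the medium: for $d=3$ it encodes the permittivity and the permeability.

Stationary scattering theory starts by excluding positive eigenvalues. An $L^2$-eigenform vanishes near infinity by Rellich's theorem, and one then appeals to unique continuation. It is known that this second step can fail for rough coefficients. This paper is about smooth coefficients. Our first theorem decides the question in every dimension and degree.

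\begin{theorem}\label{forms}
Let $0\leq p\leq d-1$.
\begin{enumerate}[(i)]
\item Suppose that $d\geq4$ and $1\leq p\leq d-2$. Let $O\subset M$ be open and non-empty, and let $\lambda_1,\ldots,\lambda_r>0$ be given, not necessarily distinct. Then any bundle metric can be changed on a compact subset of $O$ in such a way that there are non-zero $p$-forms $u_j\in C_0^\infty(O;\Lambda^pT^*M)$ with disjoint supports and
$$
\delta u_j=0,\qquad \Delta u_j=\lambda_j^2u_j .
$$
\item In all other cases, for every bundle metric and every $\lambda>0$, the only square integrable $p$-form on $M$ with $\delta\der u=\lambda^2u$ is $u=0$.
\end{enumerate}
\end{theorem}

The new statement is (i). Part (ii) follows quickly from known theorems.

\begin{rem}
Unique continuation for $\Delta$ is asserted for all bundle metrics in \cite[Prop.~2.3]{SW}. The argument there supposes that a choice of frame makes the principal symbol diagonal, which is not possible in general. Theorem \ref{forms} shows that the assertion is false for $d\geq4$. The eigenfunction expansion \cite[Prop.~2.8]{SW}, from which the Birman--Krein formula is derived, then omits the terms $f(\lambda_j)\,u_j\otimes u_j^*$, with $u_j$ normalised. Each of them contributes $\lambda_j^2f(\lambda_j)$ to the trace of $\delta\der\, f(\Delta^{1/2})$, and such terms have to be kept, as in black-box scattering \cite{DZ}. They do not arise for $d\leq3$, nor for the bundle metric induced by a Riemannian metric \cite{AKS}.
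\end{rem}

The phenomenon also occurs for Maxwell's equations in $\R^3$, once all linear media are admitted. At frequency $\lambda>0$ the equations are
\begin{equation}\label{maxwell}
\curl E=\rmi\lambda B,\qquad \curl H=-\rmi\lambda D,\qquad \begin{pmatrix}D\\B\end{pmatrix}=\calM(x)\begin{pmatrix}E\\H\end{pmatrix}.
\end{equation}
For a lossless medium $\calM$ is a Hermitian $6\times6$ matrix, and we require it to be positive definite. The two standard classes of such bianisotropic media are
\begin{equation}\label{classes}
\text{(a)}\quad \calM=\begin{pmatrix}\epsilon&\rmi\kappa\\-\rmi\kappa^T&\mu\end{pmatrix},\qquad\qquad
\text{(b)}\quad \calM=\begin{pmatrix}\epsilon&\kappa\\ \kappa^T&\mu\end{pmatrix},
\end{equation}
where $\epsilon,\mu,\kappa$ are real $3\times3$ matrices and $\epsilon,\mu$ are symmetric. Class (a) consists of the reciprocal media. Class (b) consists of the real media, for which the same law makes sense for real time-dependent fields.

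\begin{theorem}\label{maxthm}
Let $O\subset\R^3$ be open and non-empty, and let $\lambda_1,\ldots,\lambda_r>0$. In each of the classes \textup{(a)} and \textup{(b)} there is a smooth positive definite $\calM$, equal to the identity outside a compact subset of $O$, with the following property. For each $j$ the system \eqref{maxwell} with $\lambda=\lambda_j$ has a non-zero solution $(E_j,H_j)\in C_0^\infty(O;\C^6)$, and these solutions have disjoint supports.
\end{theorem}

Thus the self-adjoint Maxwell operator of this medium has eigenvalues embedded in its continuous spectrum, and outgoing solutions at these frequencies are not unique. In class (b) the field $\Re(\ee^{-\rmi\lambda_js}(E_j,H_j))$ is a real solution of the time-dependent equations that stays in a fixed compact set for all times $s$. In the language of optics it is a bound state in the continuum in a finite structure. Such states are commonly excluded unless a material parameter is zero or infinite, see \cite{Hsu}. The coupling $\kappa$ cannot be dispensed with: for $\kappa=0$ unique continuation holds by the theorem of Leis \cite{Leis}, even for $C^1$ or Lipschitz coefficients \cite{EY,NgW}.

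Our method also applies to elasticity. An \emph{elasticity tensor} $\mathbf C(x)$ is a symmetric positive definite linear map on the space of real symmetric $3\times3$ matrices. We write $\varepsilon(u)$ for the symmetric part of $\nabla u$.

\begin{theorem}\label{elast}
Let $\mathbf C_0$ be a constant isotropic elasticity tensor and let $k\in\mathbb N$. There are smooth elasticity tensors $\mathbf C$ on $\R^3$, arbitrarily close to $\mathbf C_0$ in $C^k(\R^3)$, for which
$$
\div(\mathbf C\,\varepsilon(u))=0
$$
has a solution $u\in C^\infty(\R^3;\R^3)$ that vanishes on a half-space but not identically.
\end{theorem}

Unique continuation holds for smooth isotropic tensors \cite{DR}, and there are positive results for anisotropic tensors in the plane \cite{NaW}. To our knowledge the question for general smooth tensors in three dimensions was open. We do not claim a compactly supported solution in this case.

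The closest earlier counterexamples are of two kinds. For scalar equations of second order, Pli\'s \cite{Plis63} and Miller \cite{Miller} found examples with H\"older coefficients, and Filonov \cite{Fil} obtained a compactly supported eigenfunction. Demchenko \cite{Dem} did the same for Maxwell's equations with H\"older continuous $\epsilon$ and $\mu$. None of these examples can be made Lipschitz. Secondly, Pli\'s \cite{Plis61} constructed an elliptic equation of fourth order with smooth coefficients and a compactly supported solution; see also \cite[Section 13.6]{Hor}. There the errors of the construction are absorbed in lower order coefficients, and no symmetry is preserved.

We take from this literature the scheme of handing a solution from one Fourier mode to the next in infinitely many layers, and the use of tori. We take from \cite{Plis61} the idea of exploiting a double characteristic root that is not smooth. What has to be added is the following. Each of the three systems admits a layered positive definite medium in which the decay rate of evanescent waves has a square root branch point. The position of this point moves with the direction of the wave. Near it the rate changes by about $\sqrt\ell$ across a layer of thickness $\ell$, and by changing direction this gain can be collected again in every layer. If $\sum\ell_n<\infty$ but $\sum\sqrt{\ell_n}=\infty$, the wave reaches infinite frequency within a finite distance. All errors are then absorbed in the constitutive matrix itself, which remains symmetric and positive.

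Section \ref{gluing} carries out this construction for an abstract constitutive equation. The three theorems are proved in Section \ref{proofs}. Appendix \ref{ode} contains an elementary lemma on ordinary differential equations.

\subsection{Notational convention}

We write $\T=\R/2\pi\Z$ and $Y=\T^2\times\R$, with coordinates $(x,t)=(x_1,x_2,t)$ and standard basis $e_1,e_2,e_t$. A prime denotes $\partial_t$. The product $a\cdot b$ is bilinear, also for complex vectors. A frequency $\xi\in\Z^2\setminus\{0\}$ is written as $\xi=h^{-1}(\cos\theta,\sin\theta)$ with $h>0$. We put
$$
e_\pl=(\cos\theta,\sin\theta,0),\qquad e_\perp=(-\sin\theta,\cos\theta,0),\qquad \zeta=\rmi e_\pl+ze_t\quad(z\in\C).
$$
A \emph{mode} is a function of the form $\ee^{\rmi\xi\cdot x}V(t)$, and we often suppress the exponential. In the frame $(e_\pl,e_\perp,e_t)$ the curl of a mode is
\begin{equation}\label{curl}
\curl V=\big(-V_\perp',\;V_\pl'-\rmi h^{-1}V_t,\;\rmi h^{-1}V_\perp\big).
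\end{equation}
Positive constants $c,C$ may change from line to line.

\section{Stationary modes and the gluing construction}\label{gluing}

Let $\calL$ and $\calK$ be matrix differential operators on $Y$ with constant real coefficients, both mapping $\R^l$-valued functions to $\R^k$-valued functions. A \emph{medium} is a smooth function $N$ on $Y$ whose values are real symmetric positive definite $k\times k$ matrices. We study the equation
\begin{equation}\label{abstract}
\calL w=N\calK w .
\end{equation}
An approximate solution can be made exact by changing $N$, using the next lemma.

\begin{lemma}\label{gamma}
Let $U$ and $R$ be real matrices of the same size. Assume that the columns of $U$ are linearly independent and that $U^TR$ is symmetric. Put $V=U(U^TU)^{-1}$. Then
$$
\Gamma(U,R)=RV^T+VR^T-V(U^TR)V^T
$$
is symmetric and satisfies $\Gamma(U,R)\,U=R$.
\end{lemma}

\begin{proof}
Use $V^TU=1$ and $R^TU=U^TR$.
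\end{proof}

The matrix $\Gamma(U,R)$ is linear in $R$, and it is smooth and homogeneous of degree $-1$ in $U$. If $U$ and $R$ are single columns, the only hypothesis is $U\neq0$.

\begin{definition}\label{branching}
A medium $N_0=N_0(t)$ is called \emph{branching} if there are smooth matrix functions $\sA,\sB,\sC$ of $(t,\theta,h)\in\R\times\T\times\R$ and an angle $\theta_0$ with the following properties.
\begin{enumerate}
\item[(B1)] If $\xi\in\Z^2\setminus\{0\}$ and $hy'=\sA y$, then $w=\ee^{\rmi\xi\cdot x}\sB y$ solves $\calL w=N_0\calK w$, and $\calK w=\ee^{\rmi\xi\cdot x}\sC y$.
\item[(B2)] For $(t,\theta)$ near $(0,\theta_0)$ the characteristic polynomial of $\sA(t,\theta,0)$ is
$$
\big((z-z_0)^2-\Theta\big)\big((z+z_0)^2-\Theta\big)\prod_j(z-\tilde z_j),
$$
where $z_0,\Theta,\tilde z_j$ are smooth functions of $(t,\theta)$, the functions $z_0$ and $\Theta$ are real, and the product may be empty. At $(0,\theta_0)$ the $\tilde z_j$ are distinct, $|\Re\tilde z_j|<z_0$, and
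$$
z_0>0,\qquad\Theta=0,\qquad\partial_t\Theta<0,\qquad\partial_\theta\Theta\neq0 .
$$
\item[(B3)] If $y$ is an eigenvector of $\sA(0,\theta_0,0)$ with eigenvalue $z_0$, then the real and imaginary parts of $\sC(0,\theta_0,0)y$ are linearly independent.
\end{enumerate}
\end{definition}

\begin{proposition}\label{cascade}
Let $N_0$ be branching. Then there are a medium $N$, a smooth real solution $w$ of \eqref{abstract} on $Y$, and numbers $0<t_*<t^*<1$ such that
\begin{enumerate}[(i)]
\item $w=0$ and $N=N_0$ for $t\leq0$,
\item for $t\geq t_*$ we have $N=N_0$, and $w$ is the real part of one mode of the form \textup{(B1)},
\item $\calK w$ has no zeros in $\T^2\times[t_*,t^*]$.
\end{enumerate}
The difference $N-N_0$ can be made arbitrarily small in $C^\infty(Y)$.
\end{proposition}

\begin{proof}
We first choose the layers and the frequencies. By (B2), near $(0,\theta_0)$ we can write
$$
\Theta(t,\theta)=\varrho(t,\theta)\,(\tau(\theta)-t),
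$$
where $\varrho>0$ and $\tau$ are smooth, $\tau(\theta_0)=0$, and $\tau$ has non-zero derivative at $\theta_0$. For $t<\tau(\theta)$ the eigenvalue of $\sA(t,\theta,0)$ with the largest real part is
$$
z_1=z_0+\sqrt\Theta .
$$
For $n\geq n_0$, where $n_0$ will be large, put
$$
\ell_n=n^{-3/2},\qquad t_n=\sum_{j\geq n}\ell_j,\qquad \nu_n=\exp(n^{1/8}),
$$
$$
I_n=[t_n-\tfrac13\ell_n,\;t_{n-1}+\tfrac13\ell_{n-1}],\qquad J_n=I_n\cap I_{n+1}=[t_n-\tfrac13\ell_n,\;t_n+\tfrac13\ell_n].
$$
The intervals $I_n$ and $I_{n+2}$ are disjoint. The numbers $\nu_n$ grow faster than any power of $n$, and $\nu_{n+1}/\nu_n=1+O(n^{-7/8})$. Let $\theta_n^*$ be the angle near $\theta_0$ with $\tau(\theta_n^*)=t_{n-1}+\ell_n$. Let $\xi_n=h_n^{-1}(\cos\theta_n,\sin\theta_n)$ be a point of $\Z^2$ closest to $\nu_n(\cos\theta_n^*,\sin\theta_n^*)$. Then
\begin{equation}\label{choice}
h_n^{-1}=\nu_n+O(1),\qquad \tau(\theta_n)=t_{n-1}+\ell_n+O(\nu_n^{-1}),\qquad \theta_{n+1}-\theta_n=O(\ell_n).
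\end{equation}

\emph{The modes.} On $I_n$ we have $\frac12\ell_n\leq\tau(\theta_n)-t\leq3\ell_n$. Hence the eigenvalues of $\sA(t,\theta_n,0)$ are simple and at mutual distance at least $cn^{-3/4}$, and $z_1$ exceeds the real parts of the others by at least $cn^{-3/4}$. Each spectral projection is a Lagrange interpolation polynomial in $\sA(t,\theta_n,0)$. So the projections and their $t$-derivatives are $O(n^C)$. Moreover $h_n^{-1}(\sA(t,\theta_n,h_n)-\sA(t,\theta_n,0))=O(1)$.

Let $y_n$ be a solution of $h_ny'=\sA(t,\theta_n,h_n)y$ whose value at the left endpoint of $I_n$ is an eigenvector of $\sA(t,\theta_n,0)$ for $z_1$. Let $P_1$ be the projection for $z_1$ and put $\phi_n=\log|P_1y_n|$. Lemma \ref{dominant} gives, uniformly on $I_n$,
\begin{equation}\label{rate}
|y_n-P_1y_n|=o(\ee^{\phi_n}),\qquad \phi_n'=h_n^{-1}z_1(t,\theta_n)+O(n^C).
\end{equation}
In particular every limit point of the vectors $y_n(t)/|y_n(t)|$, for $t\in I_n$ and $n\to\infty$, is an eigenvector as in (B3). Set $w_n=\Re(\ee^{\rmi\xi_n\cdot x}\sB y_n)$. This is an exact solution for the medium $N_0$. On $\T^2\times I_n$ we have
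\begin{equation}\label{modebounds}
|\calK w_n|\geq c\,\ee^{\phi_n},\qquad |\partial^\alpha w_n|\leq C_\alpha\nu_n^{|\alpha|}\ee^{\phi_n}.
\end{equation}
The first bound follows from (B3) by compactness. The second follows by differentiating the equation for $y_n$.

\emph{Comparison of neighbouring modes.} For $t\in J_n$, \eqref{choice} gives
$$
\tau(\theta_n)-t\geq(\tfrac53-o(1))\ell_n,\qquad \tau(\theta_{n+1})-t\leq(\tfrac43+o(1))\ell_n .
$$
Also $z_0(t,\theta_n)-z_0(t,\theta_{n+1})=O(\ell_n)$, and the values of $\varrho$ involved tend to $\varrho(0,\theta_0)>0$. It follows that
$$
z_1(t,\theta_n)-z_1(t,\theta_{n+1})\geq c\sqrt{\ell_n}=cn^{-3/4}.
$$
This gain is larger than the relative increase $O(n^{-7/8})$ of the frequency. By \eqref{rate} we obtain
\begin{equation}\label{gain}
\phi_n'-\phi_{n+1}'\geq c\,\nu_nn^{-3/4}\qquad\text{on }J_n .
\end{equation}
Multiply the $y_n$ successively by positive constants so that $\phi_{n+1}(t_n)=\phi_n(t_n)$. For large $n$, \eqref{gain} then implies
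\begin{equation}\label{dominance}
\begin{aligned}
\phi_{n+1}&\leq\phi_n-\sqrt{\nu_n}&&\text{on }J_n^+=[t_n+\tfrac16\ell_n,\;t_n+\tfrac13\ell_n],\\
\phi_n&\leq\phi_{n+1}-\sqrt{\nu_n}&&\text{on }J_n^-=[t_n-\tfrac13\ell_n,\;t_n-\tfrac16\ell_n].
\end{aligned}
\end{equation}
Since $\phi_n'\geq c\nu_n$, the numbers $m_n=\phi_n(t_n)$ satisfy $m_n\leq m_{n-1}-c\nu_n\ell_n$. By monotonicity and \eqref{gain}, for $n\geq n_0+3$ we have on $I_n$
\begin{equation}\label{decay}
\phi_n\leq m_{n-2}\leq m_{n_0}-\sqrt{\nu_n}.
\end{equation}

\emph{Gluing.} For $n>n_0$ choose a smooth function $\chi_n(t)$ that rises from $0$ to $1$ inside $J_n^-$, falls from $1$ to $0$ inside $J_{n-1}^+$, and is locally constant elsewhere. We can arrange that each of its derivatives is bounded by a power of $n$. Let $\chi_{n_0}$ rise in the same way and then remain equal to $1$. Put
$$
w=\sum_{n\geq n_0}\chi_nw_n\quad(t>0),\qquad w=0\quad(t\leq0).
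$$
By \eqref{modebounds} and \eqref{decay} all derivatives of $w$ tend to zero as $t\to0_+$, so $w$ is smooth.

The residual $R=\calL w-N_0\calK w$ is supported in the slabs $\T^2\times J_n^\pm$. In such a slab
\begin{equation}\label{switch}
w=w_A+\chi w_B ,
\end{equation}
where $\{A,B\}=\{n,n+1\}$, $\chi=\chi_B$, and $\phi_B\leq\phi_A-\sqrt{\nu_n}$ by \eqref{dominance}. As $w_A$ and $w_B$ are solutions, only $w_B$ contributes to $R$. Therefore
$$
|\calK w|\geq c\,\ee^{\phi_A},\qquad|\partial^\alpha\calK w|\leq C_\alpha\nu_n^{C_\alpha}\ee^{\phi_A},\qquad |\partial^\alpha R|\leq C_\alpha\nu_n^{C_\alpha}\ee^{-\sqrt{\nu_n}}\ee^{\phi_A}.
$$
Define $N=N_0+\Gamma(\calK w,R)$ in these slabs and $N=N_0$ elsewhere. Then \eqref{abstract} holds by Lemma \ref{gamma}. By homogeneity the factor $\ee^{\phi_A}$ cancels, and
$$
|\partial^\alpha(N-N_0)|\leq C_\alpha\nu_n^{C_\alpha}\ee^{-\sqrt{\nu_n}}\qquad\text{on }\T^2\times J_n^\pm,
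$$
with constants independent of $n$ and $n_0$. Hence $N$ is smooth on $Y$, and $N-N_0\to0$ in $C^\infty$ as $n_0\to\infty$. In particular $N$ is positive definite for large $n_0$. Take $t_*=t_{n_0}+\frac13\ell_{n_0}$ and $t^*=t_{n_0-1}$.
\end{proof}

\section{Proof of the Main Theorems}\label{proofs}

It suffices to treat a single frequency $\lambda$ in Theorems \ref{forms} and \ref{maxthm}, since $O$ contains $r$ disjoint balls.

\subsection{Reciprocal media}\label{recip}

Put
$$
N=\begin{pmatrix}\epsilon&\kappa\\ \kappa^T&\mu\end{pmatrix},\qquad \mathcal J_a=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \mathcal J_b=\begin{pmatrix}0&\rmi\\-\rmi&0\end{pmatrix}.
$$
In both classes $\calM$ is positive definite if and only if $N$ is. Let $w=(E,\rmi H)$ and $\mathcal J=\mathcal J_a$ in class (a), and let $w=(E,H)$ and $\mathcal J=\mathcal J_b$ in class (b). Then \eqref{maxwell} becomes
\begin{equation}\label{maxN}
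\curl w=\lambda\mathcal JF,\qquad F=Nw,
\end{equation}
where $\curl$ acts on each of the two vector fields in $w$. This is \eqref{abstract} with $\calL=\lambda^{-1}\mathcal J\curl$ and $\calK=1$. The coefficients of $\calL$ are real in class (a).

\begin{lemma}\label{maxbranch}
For \eqref{maxN}, with either choice of $\mathcal J$, there is a medium $N_0(t)$ that satisfies \textup{(B1)--(B3)} and equals $1$ for $|t|\geq1$.
\end{lemma}

\begin{proof}
Let $N=N(t)$ be any medium independent of $x$. For a mode, let $w_\pl,w_\perp,w_t\in\C^2$ be the components of the two fields, and similarly for $F$. By \eqref{curl} the system \eqref{maxN} is equivalent to
\begin{equation}\label{maxode}
w_\perp=-\rmi h\lambda\mathcal JF_t,\qquad hw_\pl'=\rmi w_t+h\lambda\mathcal JF_\perp,\qquad hF_t'=-\rmi F_\pl .
\end{equation}
Put $y=(w_\pl,F_t)\in\C^4$. The first equation gives $w_\perp$ in terms of $y$. The $t$-component of $F=Nw$ then gives $w_t$, because a principal submatrix of $N$ is invertible. Thus $w=\sB y$, and the other two equations read $hy'=\sA y$. The matrices $\sA$ and $\sB$ are smooth in $(t,\theta)$ and polynomial in $h$. This proves (B1) with $\sC=\sB$, and it shows that every mode solving \eqref{maxN} arises in this way.

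At $h=0$ the equation $\sA y=zy$ says that $w=(q_1\zeta,q_2\zeta)$ for some $q\in\C^2$, and that $\zeta\cdot F=0$ for both fields. That is,
\begin{equation}\label{symbol}
\begin{pmatrix}\zeta\cdot\epsilon\zeta&\zeta\cdot\kappa\zeta\\ \zeta\cdot\kappa\zeta&\zeta\cdot\mu\zeta\end{pmatrix}q=0 .
\end{equation}
For $t$ near $0$ choose
$$
\epsilon=\diag(4,4,1),\qquad\mu=1,\qquad\kappa=\tfrac12(\tfrac32+t)(e_1\otimes e_t+e_t\otimes e_1).
$$
This defines a positive definite $N_0$, since $\epsilon,\mu\geq1$ and $\|\kappa\|<1$. Extend it to all $t$ by convex interpolation with the identity. With $b=(\frac32+t)\cos\theta$ we have $\zeta\cdot\kappa\zeta=\rmi bz$, and the determinant in \eqref{symbol} is
$$
(z^2-4)(z^2-1)+b^2z^2=\big((z-z_0)^2-\Theta\big)\big((z+z_0)^2-\Theta\big),
$$
where
$$
z_0=\tfrac12\sqrt{9-b^2},\qquad\Theta=\tfrac14(1-b^2).
$$
This is the characteristic polynomial of $\sA(t,\theta,0)$ when its four roots are distinct, and hence always, by continuity. So (B2) holds with $\cos\theta_0=\frac23$. Finally $\zeta$ has linearly independent real and imaginary parts when $z$ is real and non-zero. This gives (B3).
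\end{proof}

\begin{proof}[Proof of Theorem \ref{maxthm} in class \textup{(a)}]
Apply Proposition \ref{cascade} to the medium of Lemma \ref{maxbranch}. We obtain $N$ and $w$ with $w=0$ for $t\leq0$. The first task is to make the solution vanish for large $t$ as well.

For $t\geq1$ the function $w$ comes from a linear ordinary differential equation with constant coefficients. So $w$ and its derivatives are $O(\ee^{C_0t})$ for some $C_0>0$. Choose an integer $m>\max(\lambda,|\xi_{n_0}|)$ with $\rho=\sqrt{m^2-\lambda^2}>C_0$. For a smooth real function $g(t)$, the fields
\begin{equation}\label{cap}
E=\ee^{g(t)+\rmi mx_1}e_2,\qquad H=(\rmi\lambda)^{-1}\curl E
\end{equation}
solve \eqref{maxwell} with
$$
\epsilon=\lambda^{-2}(m^2-g''-g'^2),\qquad\mu=1,\qquad\kappa=0 .
$$
For $g=\rho t$ this is the vacuum. By \eqref{maxode}, the corresponding mode extends from $t\geq1$ to a solution on $Y$ for the medium $N_0$. Let $v$ be the real part of this solution of \eqref{maxN}. Then $|v|\geq c\,\ee^{\rho t}$ for $t\geq1$.

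Let $\psi_1(t)$ rise from $0$ to $1$ inside $(t_*,t^*)$. Let $\psi_2$ be a translate of a fixed function, falling from $1$ to $0$ inside $(T_1,T_1+1)$, where $T_1>1$. For $\varsigma>0$ put
$$
\tilde w=\psi_2w+\varsigma\psi_1v .
$$
The residual $R=\calL\tilde w-N\tilde w$ is supported over these two intervals. Over the first we have $|\tilde w|\geq c$ and $R=O(\varsigma)$ for small $\varsigma$. Fix $\varsigma$ so small that $N+\Gamma(\tilde w,R)$ is positive definite there. Over the second we have $|\tilde w|\geq c\varsigma\ee^{\rho t}$ and $R=O(\ee^{C_0t})$ for large $T_1$. So the same is true there if $T_1$ is large. We obtain an exact solution in a smooth medium. For $t\geq T_1+1$ the solution is $\varsigma v$ and the medium is the vacuum.

For $t\geq T_1+1$ now replace $\rho t$ in \eqref{cap} by a smooth concave function $g$ that equals $\rho t$ for $t\leq T_1+2$ and is even about some point $T>T_1+2$. Then $|g'|\leq\rho$ and $g''\leq0$, so $\epsilon\geq1$. The rotation
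$$
\iota(x_1,x_2,t)=(x_1,-x_2,2T-t)
$$
commutes with $\curl$. Near $t=T$ it preserves the medium and changes the sign of the solution. We may therefore continue the medium from $t\leq T$ to $t\geq T$ as an $\iota$-invariant function, and the solution as an $\iota$-odd one. The result is a smooth medium on $Y$ with a non-zero smooth solution supported in $\T^2\times[0,2T]$.

It remains to transfer this to $\R^3$. Let $\Psi$ be an orientation preserving diffeomorphism from $\T^2\times(-1,2T+1)$ onto a tubular neighbourhood of an embedded torus in $O$. Transport $E$ and $H$ as one-forms, and $D$ and $B$ as two-forms. The curl equations are invariant, and each $3\times3$ block $Z$ of $N$ is replaced by
$$
(\det D\Psi)^{-1}\,D\Psi\;Z\;(D\Psi)^T .
$$
The new matrix is again real, symmetric and positive definite. Interpolate it with the identity, using a cut-off that equals one near the support of the solution, and extend the solution by zero.
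\end{proof}

\subsection{Real media}

\begin{proof}[Proof of Theorem \ref{maxthm} in class \textup{(b)}]
We repeat the proof of Proposition \ref{cascade} and the proof above with the complex modes in place of their real parts. The matrix $\sA(t,\theta,0)$ and all estimates for the modes are the same. The only point that changes is the correction of the medium in a slab of the form \eqref{switch}, because it must now be real while $w$ is complex.

Let $S=\Re(E\times\overline H)$ be the Poynting vector of $w=(E,H)$. For every $w$ we have
\begin{equation}\label{poynting}
\lambda\Im(\overline w\cdot\calL w)=-\div S .
\end{equation}
So $\div S=0$ for each solution in a real medium. We need two facts about the modes that we use.

First, they have $S_t=0$. For a mode solving \eqref{maxN}, $S$ is independent of $x$, and so $S_t$ is constant. By \eqref{maxode} it equals $-h\lambda\Re(\overline{w_\pl}\cdot F_t)$, which depends only on $y$. At the left endpoint of $I_n$ the vector $y_n$ is an eigenvector of $\sA(t,\theta_n,0)$ with real eigenvalue $z>0$. Put $w^0=\sB(t,\theta_n,0)y_n=(q_1\zeta,q_2\zeta)$ and $F^0=N_0w^0$. Then $w_\pl=\rmi q$ and $-\rmi F^0_\pl=zF_t$. Hence
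$$
\overline{w^0}\cdot N_0w^0=\overline q\cdot(-\rmi F^0_\pl+zF_t)=2z\,\overline q\cdot F_t
$$
is real, and $\overline{w_\pl}\cdot F_t=-\rmi\,\overline q\cdot F_t$ is purely imaginary. For the mode \eqref{cap} the identity $S_t=0$ is immediate.

Secondly, in each slab the vectors $\Re H$ and $\Im H$ of the dominant mode, divided by the size of that mode, are uniformly linearly independent. For \eqref{cap} with $g=\rho t$ this is clear. For the modes $w_n$ it follows from \eqref{rate} once we know that $q_2\neq0$ at $(0,\theta_0)$. There $z^2=2$, so $\zeta\cdot\epsilon\zeta\neq0$, and $q_2=0$ would force $q=0$ in \eqref{symbol}.

Now let $w=w_A+\chi w_B$, where $w_A$ dominates and the two modes have frequencies $\xi_A\neq\xi_B$. Put $\eta=\xi_A-\xi_B$, so that $|\eta|\geq1$. The fields $w_A$, $w_B$ and $w_A+w_B$ are solutions, and $w_B$ has $S_t=0$. Therefore the Poynting vector of $w$ satisfies
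$$
\div S=\chi'\,\Re\big(f(t)\ee^{\rmi\eta\cdot x}\big),
$$
where $f$ is bilinear in the amplitudes of $w_A$ and $\overline{w_B}$. The vector field
$$
W=\chi'\,\Re\big(\rmi f(t)\ee^{\rmi\eta\cdot x}\big)\,|\eta|^{-2}(\eta,0)
$$
has $\div W=-\div S$. Since $\Re H$ and $\Im H$ are independent, the real-linear map
$$
\C^3\to\R^3,\qquad\hat E\mapsto\Re(\hat E\times\overline H)=\Re\hat E\times\Re H+\Im\hat E\times\Im H
$$
is onto. Let $\hat E$ be the preimage of $W$ of least norm. It is smooth, linear in $W$, homogeneous of degree $-1$ in $H$, and supported in $\supp\chi'$. In the slabs $\T^2\times J_n^\pm$ it satisfies
$$
|\partial^\alpha\hat E|\leq C_\alpha\nu_n^{C_\alpha}\ee^{\phi_B}.
$$
In the two slabs used for closing up, $\hat E$ and its derivatives are $O(\varsigma)$ and $O(\ee^{C_0t})$ respectively.

Replace $E$ by $E+\hat E$. The new field has $\div S=0$, and its residual $R=\calL w-N_0w$ obeys the same bounds as before. By \eqref{poynting} we have $\Im(\overline w\cdot R)=0$. This says that the real $6\times2$ matrices $U=(\Re w,\Im w)$ and $\hat R=(\Re R,\Im R)$ have $U^T\hat R$ symmetric. The columns of $U$ are uniformly independent by the second fact. Hence $N_0+\Gamma(U,\hat R)$ is a real symmetric medium in which $w$ is a solution, and the correction satisfies the same estimates as in class (a). The rest of the proof is unchanged.
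\end{proof}

\subsection{Differential forms}

We begin with dimension four. Add to $Y$ a coordinate $x_0\in\T$, and consider forms and bundle metrics that do not depend on it. For a pair $w=(H,D)$ of vector fields on $Y$ put
$$
A=\lambda^{-2}\curl H,\qquad\varphi=-\lambda^{-2}\div D,\qquad B=\curl A,\qquad E=\nabla\varphi,\qquad \calL w=(B,E),
$$
and let $\calK=1$.

Suppose that $\calL w=Nw$. Identify $A$ and $H$ with one-forms on $Y$, and $B$ and $D$ with two-forms on $Y$. We obtain two eigenforms.
\begin{itemize}
\item The one-form $u=A+\varphi\,\der x_0$ has $\der u=B+E\wedge\der x_0$. Use the Euclidean metric in degrees other than two. In degree two use the quadratic form of $N^{-1}$ in the components $(B,E)$. As $N^{-1}(B,E)=(H,D)$, we find $\delta\der u=\curl H-(\div D)\,\der x_0=\lambda^2u$.
\item The two-form $u=H\wedge\der x_0+D$ has a differential with components $\curl H$ and $\div D$. Use in degree two the quadratic form of $N$ in the components $(H,D)$, and the Euclidean metric otherwise. Then $\delta\der u$ has components $N^{-1}(\curl\curl H,-\nabla\div D)=\lambda^2w$. So again $\delta\der u=\lambda^2u$.
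\end{itemize}
Both forms are non-zero if $w$ is.

\begin{lemma}\label{formbranch}
The equation $\calL w=Nw$ has a branching medium that equals $1$ for $|t|\geq1$.
\end{lemma}

\begin{proof}
Let $N=N(t)$, and for a mode put $y=(H_\pl,B_t,E_\pl,D_t,A_\pl,A_t)$. By \eqref{curl} the definitions of $A,\varphi,B,E$ are equivalent to the algebraic relations
$$
A_\perp=-\rmi hB_t,\qquad\varphi=-\rmi hE_\pl,\qquad E_\perp=0,\qquad H_\perp=-\rmi h\lambda^2A_t
$$
together with
\begin{align*}
hH_\pl'&=\rmi H_t+h\lambda^2A_\perp,&hB_t'&=-\rmi B_\pl,\\
hE_\pl'&=\rmi E_t,&hD_t'&=-\rmi D_\pl-h\lambda^2\varphi,\\
hA_\pl'&=\rmi A_t+hB_\perp,&hA_t'&=-\rmi A_\pl .
\end{align*}
Thus $y$ determines $H_\pl,H_\perp,B_t,E_\pl,E_\perp,D_t$. For each of the six coordinates this list contains the component of exactly one of the vectors $(H,D)$ and $(B,E)$. Since $N$ is positive definite, the relation $(B,E)=N(H,D)$ determines the other six components. This gives (B1) with $\sC=\sB$, and every mode solving the equation is obtained in this way.

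At $h=0$ the last two equations decouple and contribute the eigenvalues $\pm1$. For the first four, $\sA y=zy$ means that
$$
H=q_1\zeta,\qquad E=q_2\zeta,\qquad\zeta\cdot B=\zeta\cdot D=0 .
$$
For $t$ near $0$ define $N_0$ by
$$
B=\mu H-\kappa E,\qquad D=\kappa H+\epsilon E,
$$
$$
\mu=\diag(2,2,1),\qquad\epsilon=\diag(4,4,1),\qquad\kappa=(2+t)\,e_1\otimes e_1 .
$$
Equivalently,
$$
N_0^{-1}=\begin{pmatrix}\mu^{-1}&\mu^{-1}\kappa\\ \kappa\mu^{-1}&\epsilon+\kappa\mu^{-1}\kappa\end{pmatrix},
$$
which is symmetric and positive definite. Extend $N_0$ to all $t$ by convex interpolation with the identity. With $b=(2+t)\cos^2\theta$, the four remaining eigenvalues are the roots of
$$
(\zeta\cdot\mu\zeta)(\zeta\cdot\epsilon\zeta)+(\zeta\cdot\kappa\zeta)^2=(z^2-2)(z^2-4)+b^2 .
$$
This polynomial has the form required in (B2), with
$$
z_0^2=\tfrac12\big(3+\sqrt{8+b^2}\big),\qquad\Theta=\tfrac12\big(3-\sqrt{8+b^2}\big).
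$$
At $t=0$ and $\theta_0=\frac\pi4$ we have $b=1$ and $z_0=\sqrt3>1$, and both derivatives of $\Theta$ are as required. For an eigenvector with eigenvalue $z_0$, at least one of $H$ and $E$ is a non-zero multiple of $\zeta$. Both fields are real linear functions of $w$, so (B3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
(i) Apply Proposition \ref{cascade} and close up the solution as in Section \ref{recip}. In place of \eqref{cap} use
$$
\varphi=\ee^{g(t)+\rmi mx_1},\qquad H=0,\qquad D=(a\,\partial_1\varphi,\;0,\;\partial_t\varphi),\qquad a=m^{-2}(\lambda^2+g''+g'^2).
$$
Then $-\div D=\lambda^2\varphi$, so this is a solution for $N=\diag(1,1,1,a^{-1},1,1)$. For $g=\rho t$ we have $N=1$, and the real part of $w$ has modulus at least $c\,\ee^{\rho t}$. Taking $T$ large, we can choose the even concave function $g$ with $g''>-\lambda^2$, so that $a>0$. This time the solution is even under $\iota$.

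We obtain compactly supported non-zero solutions of $\delta\der u=\lambda^2u$ on $\T^3\times\R$, in degree $1$ and in degree $2$, for suitable smooth bundle metrics. For $d>4$ take the product with a flat torus $\T^{d-4}$. Give the forms the tensor product metric, and replace $u$ by $u\wedge\beta$, where $\beta\neq0$ is a constant form on $\T^{d-4}$. All data are independent of the new variables, so $\delta\der(u\wedge\beta)=\lambda^2u\wedge\beta$. As $\beta$ can have any degree from $0$ to $d-4$, this covers all $1\leq p\leq d-2$.

The torus $\T^{d-1}$ embeds in a ball in $\R^d$ as a hypersurface, by repeated rotation about a subspace. Hence there is a diffeomorphism $\Psi$ from $\T^{d-1}\times(-1,2T+1)$ onto an open subset of $O$. Transport the bundle metric by $\Psi$ and divide it by the Jacobian of $\Psi$ with respect to the volume forms. Then $\Psi^*$ is unitary and commutes with $\der$, and hence also with $\delta$. Interpolate with the given bundle metric away from the support of $u$. The equation $\delta\der u=\lambda^2u$ implies $\delta u=0$, and therefore $\Delta u=\lambda^2u$.

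(ii) Again $\delta u=0$ and $\Delta u=\lambda^2u$. So $u$ is smooth, and it vanishes near infinity by Rellich's theorem. If $p=0$ then $u$, and if $p=d-1$ then the coefficient of $\der u$, solves a scalar elliptic equation of second order with smooth real coefficients. By Aronszajn's theorem \cite{Aro}, such a solution vanishes on a connected open set if it vanishes on a non-empty open subset. Hence $u=0$.

The only remaining case is $d=3$ and $p=1$. In local coordinates $E=u$ is then the electric field of a solution of \eqref{maxwell} with $\kappa=0$ and smooth real symmetric positive definite $\epsilon,\mu$. Such solutions have the same unique continuation property \cite{Leis,EY}.
\end{proof}

\subsection{Elasticity}

For a symmetric matrix field $\Phi$ let
$$
(\inc\Phi)_{ij}=\sum_{k,l,m,n}\epsilon_{ikl}\,\epsilon_{jmn}\,\partial_k\partial_m\Phi_{ln},
$$
where $\epsilon_{ikl}$ is the permutation symbol. The field $\inc\Phi$ is symmetric and divergence free. Put $w=(u,\Phi)$, $\calL w=\inc\Phi$, $\calK w=\varepsilon(u)$ and $N=\mathbf C$. Then \eqref{abstract} implies $\div(\mathbf C\,\varepsilon(u))=0$.

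\begin{proof}[Proof of Theorem \ref{elast}]
By Proposition \ref{cascade} it suffices to find branching tensors $\mathbf C(t)$ arbitrarily close to $\mathbf C_0$ in $C^k$. The solution on $Y$ is then lifted to $\R^3$.

Let $\mathbf C=\mathbf C(t)$ be any smooth elasticity tensor. For a mode write $u=hU$, $\varepsilon=\varepsilon(u)$, $\sigma=\mathbf C\varepsilon$ and $y=(U,\sigma e_t)$. The strain $\varepsilon$ is the symmetric part of $\rmi e_\pl\otimes U+e_t\otimes hU'$. Its tangential $2\times2$ block is determined by $U$. This block and $\sigma e_t$ determine all of $\varepsilon$ and $\sigma$, because $\mathbf C$ is positive definite. So $hU'$ is a linear function of $y$. The equation $\div\sigma=0$ reads $h(\sigma e_t)'=-\rmi\sigma e_\pl$. We obtain $hy'=\sA y$ and $\varepsilon=\sC y$.

Define $\Phi$ by $\Phi e_\pl=0$ and
$$
\Phi_{\perp\perp}=-h^2\sigma_{tt},\qquad\Phi_{tt}=-h^2\sigma_{\perp\perp},\qquad\Phi_{\perp t}=h^2\sigma_{\perp t}.
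$$
Then $\inc\Phi-\sigma$ is a divergence free symmetric mode whose $\perp\perp$, $\perp t$ and $tt$ components vanish. The three components of its divergence show that it is zero. This proves (B1).

The equation $\sA y=zy$ says that $\varepsilon$ is the symmetric part of $\zeta\otimes U$ and that $\sigma\zeta=0$. We write this as $Q(z)U=0$ with a $3\times3$ matrix $Q(z)$. If $\varepsilon$ were a complex multiple of a real matrix, the same would hold for $\sigma$. Then $\sigma\overline\zeta=0$, and so $\mathbf C\varepsilon\cdot\overline\varepsilon=\overline U\cdot\sigma\overline\zeta=0$. This forces $\varepsilon=0$ and $y=0$. Thus (B3) holds.

It remains to arrange (B2). Write $\mathbf C_0\varepsilon\cdot\varepsilon=a(\tr\varepsilon)^2+2m|\varepsilon|^2$ and $P=a+2m$. Positivity gives $m>0$ and $a+m>0$. For small real $\beta_1,\beta_2,\beta_3$ define
$$
\mathbf C\varepsilon\cdot\varepsilon=\mathbf C_0\varepsilon\cdot\varepsilon+4\beta_1(\varepsilon_{11}\varepsilon_{22}-\varepsilon_{12}^2)+\beta_2\varepsilon_{11}^2+2\beta_3\varepsilon_{tt}(\varepsilon_{11}+\varepsilon_{22}).
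$$
In the frame $(e_\pl,e_\perp,e_t)$, with $b=a+m+\beta_3$ and $n=(\cos\theta,-\sin\theta,0)^T$, we have
$$
Q(z)=\begin{pmatrix}mz^2-P&0&\rmi bz\\0&mz^2-m+\beta_1&0\\ \rmi bz&0&Pz^2-m\end{pmatrix}-\beta_2\cos^2\theta\;nn^T .
$$
Its determinant is a real even polynomial in $z$. Up to a constant factor it is the characteristic polynomial of $\sA$; as before, it suffices to see this where the roots are distinct. With $\tilde P=P+\beta_2\cos^4\theta$ it equals
$$
Q_{\perp\perp}(z)\,\big[(mz^2-\tilde P)(Pz^2-m)+b^2z^2\big]+O(\beta_2^2).
$$
For $\beta_2=\beta_3=0$ the bracket is $Pm(z^2-1)^2$.

Fix a small $\beta_1>0$. For all sufficiently small $\beta_2,\beta_3$ there is then a pair of simple real roots $\pm\tilde z$ close to $\pm\sqrt{1-\beta_1/m}$. The complementary factor is $z^4-s_1z^2+s_2$, with smooth real coefficients. It has the form required in (B2), with $4z_0^2=s_1+2\sqrt{s_2}$ and $4\Theta=s_1-2\sqrt{s_2}$. Here $z_0$ is close to $1$, so that $\tilde z<z_0$, and
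\begin{align*}
4Pm\,\Theta&=\big(\sqrt{P\tilde P}-m\big)^2-b^2+O(\beta_2^2)\\
&=(a+m)(\beta_2\cos^4\theta-2\beta_3)+O(\beta_2^2+\beta_3^2).
\end{align*}
Take $\theta_0=\frac\pi4$ and $\beta_2>0$ small. By the implicit function theorem there is $\beta_3^0=O(\beta_2)$ with $\Theta=0$ at $(\beta_3^0,\theta_0)$, and $\partial\Theta/\partial\beta_3<0$ there. Since $\Theta$ is independent of $\theta$ when $\beta_2=0$, we also have
$$
4Pm\,\partial_\theta\Theta=-(a+m)\beta_2+O(\beta_2^2)\neq0
$$
at this point. Finally let $\beta_3=\beta_3^0+\beta_2\,t\chi(t)$, where $\chi\in C_0^\infty(\R)$ equals one near $0$. The resulting tensor is branching, and it is as close to $\mathbf C_0$ in $C^k$ as we wish.
\end{proof}

\appendix

\section{The dominant solution of the mode equation}\label{ode}

The following is a standard invariant cone argument. We include it because the dependence on the spectral gap matters in Section \ref{gluing}.

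\begin{lemma}\label{dominant}
Let $A_0$ and $A_1$ be smooth $r\times r$ matrix functions on a compact interval $I$. Suppose that $A_0$ has simple eigenvalues $z_1,\ldots,z_r$ with spectral projections $P_j$, that $z_1$ is real, and that for some $\gamma,L>0$
$$
\Re z_j\leq z_1-\gamma\quad(j\geq2),\qquad\|P_j'\|+\|P_jA_1\|\leq L\quad(j\geq1).
$$
Let $h>0$, and let $y\neq0$ solve $y'=(h^{-1}A_0+A_1)y$ with $y=P_1y$ at the left endpoint of $I$. If $Lh/\gamma$ is sufficiently small, then on $I$
$$
|y-P_1y|\leq C(Lh/\gamma)^{1/2}|P_1y|,\qquad\big|(\log|P_1y|)'-h^{-1}z_1\big|\leq CL .
$$
The smallness condition and the constant $C$ depend only on $r$.
\end{lemma}

\begin{proof}
The vectors $y_j=P_jy$ satisfy
$$
y_j'=h^{-1}z_jy_j+(P_j'+P_jA_1)y .
$$
Put $a=|y_1|$ and $b=(\sum_{j\geq2}|y_j|^2)^{1/2}$. As long as $b\leq a$ we have $|y|\leq Ca$, and therefore
$$
|a'-h^{-1}z_1a|\leq CLa,\qquad(b^2)'\leq2h^{-1}(z_1-\gamma)b^2+CLab .
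$$
Hence $q=b^2/a^2$ satisfies $q'\leq-2\gamma h^{-1}q+CL$. Since $q=0$ at the left endpoint, it follows that $q\leq CLh/\gamma$. If this number is less than one, the inequality $b\leq a$ persists on all of $I$, and both estimates follow.
\end{proof}

\end{document}
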